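\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{defn}[subsection]{Definition}

\newcommand{\nc}{\newcommand}
\nc{\ssec}{\subsection}
\nc{\on}{\operatorname}
\nc{\BA}{\mathbb A}\nc{\BC}{\mathbb C}\nc{\BG}{\mathbb G}\nc{\BH}{\mathbb H}
\nc{\BP}{\mathbb P}\nc{\BT}{\mathbb T}\nc{\BZ}{\mathbb Z}
\nc{\CD}{\mathcal D}\nc{\CE}{\mathcal E}\nc{\CF}{\mathcal F}\nc{\CG}{\mathcal G}
\nc{\CI}{\mathcal I}\nc{\CM}{\mathcal M}\nc{\CO}{\mathcal O}\nc{\CS}{\mathcal S}
\nc{\CW}{\mathcal W}\nc{\CZ}{\mathcal Z}\nc{\U}{\mathfrak U}\nc{\sF}{\mathsf F}
\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}\nc{\fp}{\mathfrak p}
\nc{\eps}{\varepsilon}\nc{\ba}{\mathbf a}\nc{\bp}{\mathbf p}
\nc{\IC}{\on{IC}}\nc{\IH}{\on{IH}}\nc{\Sym}{\on{Sym}}\nc{\ad}{\on{ad}}
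\nc{\Ch}{\on{Ch}}\nc{\Map}{\on{Map}}\nc{\res}{\on{res}}\nc{\Fock}{\on{Fock}}

\begin{document}

\title{$\CW$-algebras via Uhlenbeck spaces of arbitrary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be any smooth complex projective surface, and $G$ a simple group of
type $A$, $D$ or $E$. We prove that the principal $\CW$-algebra of $G$, with
coefficients in $H^*(S)$, acts on the intersection cohomology of the Uhlenbeck
spaces of $G$-bundles on $S$, summed over all instanton numbers. (For
obstructed bundles the IC sheaf is replaced by a canonical virtual version.)
The central charge is $\on{rk}(G)\,c_2(S)+h^\vee\dim(G)\,c_1(S)^2$.

This extends the AGT correspondence of Braverman, Finkelberg and Nakajima from
the affine plane to all projective surfaces. To do so we show that their
operators come from morphisms of complexes which are defined for all families
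of Uhlenbeck bundles at once.
\end{abstract}

\maketitle

\section*{Introduction}

\ssec{}
Fix a smooth complex projective surface $S$, and a connected complex group $G$
whose Lie algebra $\fg$ is simple of type $A$, $D$ or $E$. Write $r$ for its
rank and $h^\vee$ for its Coxeter number. The Uhlenbeck space $\U^k(S)$
parametrizes pairs $(F,D)$, where $F$ is a $G$-bundle on $S$ of instanton number
$k(F)$, and $D$ is an effective $0$-cycle of degree $k-k(F)$.

For bundles on $\BP^2$ framed along a line, these spaces were constructed by
Braverman, Finkelberg and Gaitsgory \cite{BFG}; we denote them by $\U^n$.
The stalks of their IC sheaves, computed in the same paper, add up to the
character of a Verma module over the principal $\CW$-algebra of $\fg$.
Following the conjecture of \cite{AGT} and its proofs in type $A$
\cite{MO,SV}, Braverman, Finkelberg and Nakajima \cite{BFN} explained this by
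constructing a $\CW$-algebra action on the equivariant intersection cohomology
of the $\U^n$.

It is expected that the plane is not special: a vertex algebra should act on
the cohomology of the instanton moduli spaces of any four-manifold, see
\cite{FG}. For vector bundles on surfaces such actions are known. They begin
with the Heisenberg algebra of Nakajima, Grojnowski and Baranovsky
\cite{Na,Gro,Ba1} and Lehn's Virasoro algebra \cite{Le}, and include the
$\CW$-algebras of Negu\c{t} \cite{Ne} and of Mellit, Minets, Schiffmann and
Vasserot \cite{MMSV}. All of them use Hecke correspondences between moduli of
torsion-free sheaves, which are not available in types $D$ and $E$. The method
of \cite{BFN} covers these types, but it rests on localization with respect to
a torus that moves the plane and the framing. We know of no previous action
for a group of type $D$ or $E$ on a general surface. In this paper we
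construct one.

\ssec{} \label{setup}
Let $\CM$ be any set of isomorphism classes of $G$-bundles on $S$ whose
instanton numbers are bounded below, for instance the stable or the semistable
ones. We regard the pairs $(F,D)$ with $F\in\CM$ as a topological stack
$\U^k(S)$. A family is continuous when the bundles vary continuously away from
$D$ and the instanton charge is locally conserved (Definition~\ref{family}).

We construct a canonical complex $\CI$ on $\U^k(S)$, whose stalk at
$(F,\sum n_is_i)$ is $\bigotimes\IH^*(\U^{n_i})$, and we put
$$\BH_k=H^*(\U^k(S),\CI).$$
Suppose that $F\in\CM$ is an open condition in families and implies
$H^2(S,\ad F)=0$. We show that $\U^k(S)$ is then locally modelled on
$H^1(S,\ad F)\times\prod\U^{n_i}$, and that $\CI$ is its IC sheaf, shifted to
begin in degree $0$. So in this case $\BH_k=\IH^*(\U^k(S))$.

Let $\CW$ be the integral form of the principal $\CW$-algebra of $\fg$, recalled
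in Sect.~\ref{recollection}. It is a vertex algebra over $\BC[c_1,c_2]$, where
$c_1=\eps_1+\eps_2$ and $c_2=\eps_1\eps_2$ in the notation of \cite{BFN}. The
field of an element $v$ of conformal weight $|v|$ is $\sum v_mz^{-m-|v|}$. The
products $v_{(j)}w$ with $j\ge0$ are divisible by $c_2$. Our main result is:

\begin{thm} \label{main}
There are canonical operators $v_m(\gamma):\BH_k\to\BH_{k-m}$, for $m\in\BZ$,
bilinear in $v\in\CW$ and $\gamma\in H^*(S)$, with the following properties.
\begin{enumerate}
\item $\mathbf 1_m(\gamma)=\delta_{m,0}\int_S\gamma$, \
$(c_jv)_m(\gamma)=v_m(c_j(S)\gamma)$, \
$(\partial v)_m(\gamma)=-(m+|v|)\,v_m(\gamma)$.
\item If $\sum\gamma'\otimes\gamma''$ is the direct image of $\gamma$ under the
diagonal $\Delta:S\to S\times S$, then
$$({:}vw{:})_m(\gamma)=\sum_{j\le-|v|}\sum v_j(\gamma')w_{m-j}(\gamma'')
+\sum_{j>-|v|}\sum w_{m-j}(\gamma')v_j(\gamma'').$$
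\item The supercommutators are
$$[v_m(\beta),w_n(\gamma)]=\sum_{j\ge0}\binom{m+|v|-1}{j}
\bigl(c_2^{-1}v_{(j)}w\bigr)_{m+n}(\beta\gamma).$$
\item Let $\chi_v\in H^*_{G\times GL_2}(pt)$ be the eigenvalue of $v_0$ on the
highest vector of the universal Verma module. On the open locus $D=0$, the
operator $v_0(\gamma)$ is the cup product with
$\int_S\gamma\cdot\chi_v(F,TS)$.
\end{enumerate}
\end{thm}

By (4), the tautological classes attached to a set of basic invariant
polynomials of $\fg$ extend to operators on $\BH_k$. For the Virasoro field
$L\in\CW$, relation (3) reads
\begin{equation} \label{Vir}
[L_m(\beta),L_n(\gamma)]=(m-n)L_{m+n}(\beta\gamma)+\frac{m^3-m}{12}\,\delta_{m,-n}
\int_S\beta\gamma\,\bigl(r\,c_2(S)+h^\vee\dim\fg\;c_1(S)^2\bigr).
\end{equation}
For $\beta=\gamma=1$ this is the central charge predicted in \cite{ABT} from
the anomaly of the six-dimensional $(2,0)$ theory. Here is a first consequence
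for the topology of the moduli spaces.

\begin{cor} \label{Verma}
Let $S$ be a del Pezzo or a K3 surface, and let $\CM$ consist of the slope-stable
bundles. For every $j$, the space $\bigoplus_k\IH^{j+\dim\U^k(S)}(\U^k(S))$ is
a direct sum of irreducible Verma modules over the Virasoro algebra. In
particular, $\IH^i(\U^k(S))$ embeds into $\IH^{i+2h^\vee}(\U^{k+1}(S))$ for all
$i$ and $k$.
\end{cor}

We do not treat non-simply-laced groups or non-algebraic four-manifolds. We
use no algebraic structure on $\U^k(S)$; for algebraic models see
\cite{Li,Bal,Ba2}. When $\CM$ contains bundles with infinite automorphism
groups, $\BH_k$ is the cohomology of the stack, not of a coarse moduli space.

\ssec{}
The operator $v_m$ ought to be a modification at a single point $x\in S$, and
so it should be determined by the case of the plane. Two things stand in the
way. The operators of \cite{BFN} are defined on cohomology and not on
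sheaves. Also, morphisms in a derived category cannot be glued from local pieces.

We handle both by working with all families of Uhlenbeck bundles at once,
remembering only the germ of the surface along $D$ and $x$. The resulting
classifying stack has one stratum for each singularity type, and each stratum
has the homotopy type of the classifying space of a reductive group. Since the
IC stalks of \cite{BFG} are even, nothing obstructs the extension of a
morphism from one stratum to the next. Moreover, a morphism is determined by
its equivariant stalks, so all relations can be checked on the plane. To obtain
a morphism with the prescribed stalks $v_m$, we must verify one divisibility
condition for each instanton number. We do this in codimension one on the
space of equivariant parameters.

The plan is modelled on the classifying spaces for multisingularities of
Rim\'anyi--Sz\H{u}cs and Kazarian \cite{RS,Ka}, and on Rim\'anyi's restriction
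equations \cite{Ri}; we apply it to morphisms of complexes instead of
cohomology classes. The parity argument is the usual one, cf.\ \cite{JMW}. The
reduction to Levi subgroups of rank one is taken from \cite{MO,BFN}.

\ssec{}
The paper is organized as follows.

Part I is geometric. Section 1 defines families and shows that $\U^n$ is a fine
moduli space for them. Section 2 shows that any family is locally induced from
products of the $\U^n$, in an essentially unique way. Section 3 describes the
local structure of $\U^k(S)$.

Part II contains the formalism. Section 4 proves the gluing theorem. Section 5
constructs $\CI$ and defines local operators.

Part III concerns the $\CW$-algebra. Section 6 states the results of
\cite{BFN} that we use. Section 7 proves that the $v_m$ are local, and
Section 8 deduces Theorem~\ref{main} and Corollary~\ref{Verma}.

All sheaves and cohomology groups have complex coefficients.

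\bigskip
\centerline{{\bf Part I}: {\Large Families of Uhlenbeck bundles}}

\section{Families}

\ssec{} \label{conventions}
Spaces are locally compact, Hausdorff and second countable. A {\it relative
surface} $\CS\to B$ is a space covered by open sets $B'\times\Omega$, with
$B'\subset B$ and $\Omega\subset\BC^2$ open, whose transition maps are
holomorphic along the fibers. A function or bundle on $\CS$ is called
holomorphic if it is continuous, and holomorphic along the fibers.

We use Grauert's theorem with parameters \cite{Gra} in the following form. If
$P$ is a Stein compact in a surface, a holomorphic $G$-bundle given near
$B\times P$ is, locally on $B$, pulled back from a neighborhood of $P$. The
identification can be made to respect a given trivialization along a smooth
curve.

The instanton number is the characteristic number attached to the quadratic
form $-\frac12(\ba,\ba)$ on a Cartan subalgebra $\fh$, where $(\alpha,\alpha)=2$
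for the roots.

\begin{defn} \label{family}
A family over $B$ consists of a relative surface $\CS$, an effective $0$-cycle
$D_b$ on each fiber $\CS_b$, and a holomorphic $G$-bundle $F$ on the complement
of the union $|D|$ of their supports. We require:

{\em (a)} $|D|$ is closed in $\CS$ and proper over $B$.

{\em (b)} Each $F_b$ extends to a holomorphic bundle $\overline F_b$ on $\CS_b$.

{\em (c)} Let $\Omega$ be a closed coordinate ball such that
$B'\times\partial\Omega$ misses $|D|$, and trivialize $F$ topologically on
$B'\times\partial\Omega$. Then the charge in $\Omega$, that is, $\deg(D_b|_\Omega)$
plus the relative instanton number of $\overline F_b|_\Omega$, is locally
constant on $B'$.
\end{defn}

By additivity, (c) holds for any compact domain in place of a ball. The
$B$-points of the stack $\U^k(S)$ are the families with $\CS=B\times S$, of
total charge $k$, with all $\overline F_b\in\CM$.

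\ssec{The plane} \label{plane}
Let $z_1,z_2$ be the coordinates on $\BA^2=\BP^2-\ell_\infty$. A family on
$B\times\BP^2$ is {\it framed} if $D$ lies in $\BA^2$ and $F$ is trivialized
along $\ell_\infty$. Framed bundles lift uniquely to the simply connected cover
of $G$, so the space $\U^n$ depends only on $\fg$. We take the following facts
from \cite[Sects.~3--8]{BFG}.
\begin{itemize}
\item $\U^n$ is an affine variety of dimension $2h^\vee n$. Its points are the
framed pairs $(F,D)$ of charge $n$, and dilations contract it to the
{\it vertex} $(\text{trivial bundle},\,n\cdot0)$.
\item The stalk of $\IC(\U^n)$ at the vertex lives in even degrees. By duality,
so does the costalk.
\item For a nonzero linear form $\pi$ on $\BA^2$, let $\varpi_\pi(F,D)$ be the
sum of $\pi(D)$ and the divisor of jumping lines of $F$ in the pencil
$\pi=\mathrm{const}$. Then $\varpi_\pi:\U^n\to\Sym^n\BA^1$ is a morphism.
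\item The set $|D|\subset\U^n\times\BP^2$ is closed, and the bundles $F$ form a
framed bundle on its complement. (In \cite[Sect.~8]{BFG} this bundle is defined
near each line that misses $D$, and the pieces are identified off a subset
finite over $\U^n$. The identifications extend by Hartogs' theorem.)
\end{itemize}

\ssec{} \label{transition}
Take a framed family, and let $R$ be large, locally on the base. The bundle is
trivial on each line $z_i=\mathrm{const}$ with $|z_i|>R$. The framing therefore
spreads along these lines to a trivialization $t_i$ over $\{|z_i|>R\}$. The
function $g=t_1^{-1}t_2$ tends to $1$ as either variable tends to infinity.
So, in a faithful representation, $g-1$ is {\it doubly negative}: its Laurent
series contains only monomials $z_1^iz_2^j$ with $i,j<0$.

Conversely, suppose that a family is given on a bidisc of radius larger than
$R$, with trivializations over the parts $|z_1|>R$ and $|z_2|>R$, whose
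transition function is of this form. Gluing in two trivial bundles, we get a
framed family on $\BP^2$. The same data give a family on $\BP^1\times\BP^1$
framed along the two lines at infinity, and the two notions of framed family
are equivalent.

The factorization isomorphisms of \cite[Sect.~6]{BFG} are obtained by cutting
and regluing along non-jumping lines $z_1=\mathrm{const}$. In particular, they
do not change the bundle near $D$.

\begin{lem} \label{moduli}
The data over $\U^n$ form a family. Every framed family of charge $n$ is its
pull-back, by a unique continuous map and a unique isomorphism. The maps
$\U^{n-p}\times\BA^2\to\U^n\times\BA^2$, $(F,D,x)\mapsto(F,D+px,x)$, are closed
embeddings.
\end{lem}

\begin{proof}
Consider framed data satisfying (a) and (b). Triviality on a line is an open
condition, so the support of $\varpi_\pi$ is upper semicontinuous. If the
boundary of a disc misses this support, the degree of $\varpi_\pi$ in the disc
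is the charge in the tube swept out by the corresponding lines. Hence (c)
implies that every $\varpi_\pi$ is continuous. The converse follows by taking
$\pi$ injective on $|D_b|$. This proves the first assertion.

Let $\Theta$ be the collection of the Laurent coefficients of $g$ and of the
coordinates of all the $\varpi_\pi$. It is continuous in any framed family. It
is injective on $\U^n$: the function $g$ determines $F$ near $\ell_\infty$,
hence everywhere, and then the cycles $\pi(D)$ determine $D$. The components of
$\Theta$ are homogeneous of positive degree under dilations. Finitely many of
them have no common zero on the link of the vertex, which is compact. So
$\Theta$ is proper, and is a homeomorphism of $\U^n$ onto its image. This gives
the continuity of the classifying map, and also the last assertion.

The fiberwise isomorphisms between a framed family and the pull-back are
unique. They are continuous near infinity, since they preserve $t_1$ and $t_2$.
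Any point outside $|D_b|$ lies on a large disc in a line that misses $|D_b|$.
Both families can be trivialized near this disc, and Cauchy's formula gives
continuity at the point.
\end{proof}

\section{Charts}

\ssec{} \label{types}
We allow families to be decorated. Fix a finite set $J$ of {\it marks} and a
finite set of {\it colors}. A decoration consists of continuous sections $x_j$,
$j\in J$, of $\CS\to B$, and a locally constant coloring of $\CS$. The
{\it special locus} $\CZ\subset\CS$ is the union of $|D|$ and the marks.

A {\it morphism} from a family over $B$ to a family over $B'$ is a continuous
map $B\to B'$, together with a germ along $\CZ$ of an isomorphism between the
first family and the pull-back of the second. Thus only a neighborhood of $\CZ$
matters. We denote a family by its base.

The {\it type} $\sigma$ of a point $b$ is the isomorphism class of the finite
set $\CZ_b$, where each $s\in\CZ_b$ is labelled by its multiplicity $n_s\ge0$
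in $D_b$, the set $J_s$ of marks at $s$, and its color. Let $B_\sigma$ be the
set of points of type $\sigma$. The {\it prototype} of $\sigma$ is the obvious
family over
$$K_\sigma=\prod_{s}\U^{n_s}\times(\BA^2)^{J_s},$$
whose surface is a disjoint union of planes, one for each $s$. It is
equivariant under
$$\Gamma_\sigma=\Bigl(\prod_sG\times\on{Aff}(\BA^2)\Bigr)\rtimes\on{Aut}(\sigma).$$
The points of type $\sigma$ in $K_\sigma$ form the orbit of the origin, whose
stabilizer is $(\prod_sG\times GL_2)\rtimes\on{Aut}(\sigma)$.

A {\it chart} near a subset of $B_\sigma$ is a morphism from a neighborhood of
this subset to $K_\sigma$. It is {\it centered} if it sends $B_\sigma$ to the
origin. A centered chart gives a {\it frame} at each $b\in B_\sigma$: a
labelling of $\CZ_b$, together with a basis of $T_s\CS_b$ and a point in the
fiber of $\overline F_b$ at each $s\in\CZ_b$.

\begin{prop} \label{charts}
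{\em (a)} Every point of $B_\sigma$ has a chart.

{\em (b)} Suppose that two centered charts near a compact set $C\subset B_\sigma$
give the same frames. Then, near $C$, they are the two ends of a chart for the
pull-back family over $B\times[0,1]$, defined near $C\times[0,1]$.
\end{prop}

\begin{proof}
The special points can be treated one at a time. We first give a procedure that
produces charts. Let $z=(z_1,z_2)$ be fiberwise coordinates, vanishing at the
special point over $C$. For small $\rho$ put
$$\Omega=\{|z_1|,|z_2|\le\rho\},\qquad\Omega_i=\Omega\cap\{|z_i|\ge\rho/2\}.$$
Over a small neighborhood of $C$, the sets $\Omega_i$ miss $\CZ$. Suppose we
have trivializations $t_i$ of $F$ near $\Omega_i$, which for $b\in C$ are
restrictions of one trivialization of $\overline F_b$ near $\Omega$.

Consider the Banach algebra of Laurent series with the norm
$\sum|a_{ij}|\sup_{\Omega_1\cap\Omega_2}|z_1^iz_2^j|$. It is the direct sum of
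three closed subalgebras, spanned by the monomials with
$$j\ge0,\qquad\quad i<0,\ j<0,\qquad\quad i\ge0,\ j<0.$$
Near $C$ the function $g=t_1^{-1}t_2$ is close to $1$. By the inverse function
theorem, it has a unique factorization $g=e^{X_1}e^Xe^{X_2}$, where $X_1,X,X_2$
are small $\fg$-valued elements of these three subalgebras. Since $X_i$ is
defined on $\Omega_i$, we get new trivializations $t_1e^{X_1}$ and
$t_2e^{-X_2}$, with transition function $e^X$. By \ref{transition}, they extend
$F|_\Omega$ to a framed family on $\BP^2$, which over $C$ is the vertex.
Lemma~\ref{moduli} now gives a chart, the {\it normalization} of $(z,t_1,t_2)$.
If $(z,t_1,t_2)$ already come from a chart as in \ref{transition}, then
$X_1=X_2=0$ and we recover this chart.

For (a), trivialize $\overline F_b$ near $\Omega$. By \ref{conventions}, the
restrictions of this trivialization to the Stein compacts $\Omega_i$ spread to
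the nearby fibers. Now normalize.

For (b), let $(z^0,t_i^0)$ and $(z^1,t_i^1)$ be the data of the two charts, and
put $z^\tau=(1-\tau)z^0+\tau z^1$. Over $C$ all the $z^\tau$ have the same
differential at the special point. So, for small $\rho$ and over a small
neighborhood of $C$, they are coordinates, and both $t_i^0$ and $t_i^1$ are
defined near the corresponding sets $\Omega_i^\tau$. Write $t_i^1=t_i^0f_i$.
Over $C$, both $f_1$ and $f_2$ are restrictions of one holomorphic map with
value $1$ at the origin. We may therefore assume that they are close to $1$.
The normalization of $\bigl(z^\tau,\,t_i^0\exp(\tau\log f_i)\bigr)$ is the
required chart.
\end{proof}

\ssec{} \label{Ch}
Write $\tau\le\sigma$ if the type $\tau$ occurs in $K_\sigma$. By
Proposition~\ref{charts}(a), only types $\le\sigma$ occur near a point of type
$\sigma$. The relation is a partial order, because a smaller type has either
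smaller total multiplicity, or the same multiplicity and more special points.

From now on $\Sigma$ is a finite set of types closed under passing to smaller
types, and $\sF_\Sigma$ is the category of families in which only types from
$\Sigma$ occur. Let $\sigma$ be maximal in $\Sigma$, and put
$\Sigma'=\Sigma-\{\sigma\}$. Then $B_\sigma$ is closed for every
$B\in\sF_\Sigma$.

Germs of charts form a sheaf on $B_\sigma$. The sheaf of germs of continuous
maps $B\to\Gamma_\sigma$ acts on it. The action is free, since an automorphism
of a plane with a bundle is trivial if it is trivial on an open set. Let
$\Ch(B)$ be the set of global sections of the quotient sheaf.

\begin{cor} \label{contractible}
For every $B\in\sF_\Sigma$, the simplicial set $\Ch(B\times\Delta^\bullet)$ is
contractible.
\end{cor}

\begin{proof}
We first show that the quotient sheaf is soft. Softness is a local property
\cite[II.3.4.1]{Go}, so we may assume that a centered chart $f_1$ exists
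everywhere. Take a section given near a compact set $C$. Its representatives
that are centered and have the same frames as $f_1$ form a torsor under the
germs of maps $B\to\Gamma_\sigma$ equal to $1$ on $B_\sigma$. This sheaf of
groups is soft, so there is such a representative $f_0$. Join $f_0$ to $f_1$
over a compact neighborhood of $C$ by Proposition~\ref{charts}(b). Restrict the
homotopy to the graph of a function that is $0$ near $C$ and $1$ outside a
smaller neighborhood. The result extends the given section.

Compatible sections over the faces of $B\times\Delta^j$ glue to a section over
$B\times\partial\Delta^j$, because germs of maps to $\Gamma_\sigma$ extend from
closed subsets. This section extends to a collar by retraction, and then to
$B\times\Delta^j$ by softness.
\end{proof}

\section{The local structure of Uhlenbeck spaces}

\ssec{}
Let $F$ be a bundle on $S$, and put $V=\ad F$. We also allow $F$ to be a framed
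bundle on $S=\BP^2$; in that case $V=\ad F(-\ell_\infty)$ and all families are
framed. Let $D=\sum n_is_i$.

\begin{prop} \label{product}
Suppose that $H^2(S,V)=0$. There is a family on $S$ with central member
$(F,D)$, over a neighborhood $Y$ of the origin in
$H^1(S,V)\times\prod\U^{n_i}$, with the following properties.

{\em (a)} The projection $Y\to\prod\U^{n_i}$ is a chart.

{\em (b)} Take a family on $S$ over $B$ and an isomorphism of its member at $b$
with $(F,D)$. Near this isomorphism, the space of isomorphisms between members
of $B$ and members of $Y$ is homeomorphic over $B$ to a neighborhood of $(b,0)$
in $B\times H^0(S,V)$.
\end{prop}

Part (b) says that $Y$ is a local atlas of the Uhlenbeck stack. In the framed
case $H^0=H^2=0$, so by Lemma~\ref{moduli} the space $Y$ is a neighborhood of
$(F,D)$ in $\U^n$.

\begin{proof}
Choose a finite map $\pi:S\to\BP^2$, \'etale over the origin, whose fiber over
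the origin contains $|D|$ and misses the framing line. Allowing $n_i=0$, we may
assume that this fiber is $\{s_i\}$. For small $\rho$, cover $\BP^2$ by the
closed polydiscs
$$P_0=\Omega,\quad P_1=\{|z_1|\ge\rho/2,\ |z_2|\le2|z_1|\},\quad
P_2=\{|z_2|\ge\rho/2,\ |z_1|\le2|z_2|\}.$$
Then $P_0\cap P_i=\Omega_i$, in the notation of Proposition~\ref{charts}.

\smallskip
\noindent{\it Step 1: the linear problem.}
For $I\subset\{0,1,2\}$ let $P_I$ be the corresponding intersection, and
$U_I\supset P_I$ the standard affine open set. Let $\mathcal A_I$ be the
completion of $\CO(U_I)$ in the norm $\sum|a_m|\sup_{P_I}|z^m|$. For a vector
bundle $E$ on $\BP^2$, let $C^\bullet(E)$ be the \v Cech complex with terms
$\mathcal A_I\otimes_{\CO(U_I)}E(U_I)$. We claim that it is the direct sum of
$H^\bullet(\BP^2,E)$ and a contractible complex of Banach spaces.

The bundle $E$ has a finite right resolution by sums of bundles $\CO(l)$ with
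$l\ge0$, and the resolution splits over each $U_I$. So we may take $E=\CO(l)$.
The complex is then an $\ell^1$-sum of finite complexes, one for each monomial
$z^m$. Put
$$\psi_m=\log|z^m|-l\log\max(1,|z_1|,|z_2|).$$
The basis vector attached to $I$ has norm $\exp\sup_{P_I}\psi_m$, and is absent
if this number is infinite. Discard the finitely many $m$ for which $\psi_m$ is
bounded above. In the coordinates $\log|z_i|$, each set $\{\psi_m>c\}$ is
nonempty and convex, and it is covered by the convex sets $P_i$. The nerve of
this cover is contractible. Hence the basis vectors of norm $\le e^c$ span an
acyclic subcomplex, for every $c$. So there is a contraction which respects the
filtration by norms. Its matrix can be taken from a finite list independent of
$m$, and the claim follows.

Put $C^\bullet=C^\bullet(\pi_*V)$. Its terms are Banach Lie algebras. Since
$H^2(S,V)=0$, we can write $C^1=dC^0\oplus H^1(S,V)\oplus C'$, where
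$d:C'\to C^2$ is an isomorphism.

\smallskip
\noindent{\it Step 2: the family.}
Trivialize $F$ near $\pi^{-1}(P_0)$, which is a disjoint union of bidiscs. A
point $\kappa\in\prod\U^{n_i}$ near the origin gives an Uhlenbeck bundle on
these bidiscs, with trivializations $t_1,t_2$ and transition function
$g(\kappa)\in\exp C^2$. Given a small $\theta\in C^1$, we glue this bundle to
the restrictions of $F$ over $P_1$ and $P_2$ by the functions $e^{\theta_{ij}}$.
The cocycle condition is
$$e^{\theta_{01}}e^{\theta_{12}}e^{-\theta_{02}}=g(\kappa).$$
The derivative of the left-hand side at $0$ is $d$. By the implicit function
theorem, the small solutions $(\theta,\kappa)$ with $\theta\in H^1(S,V)\oplus C'$
are parametrized by a neighborhood $Y$ as in the statement. Property (a) holds
by construction.

\smallskip
\noindent{\it Step 3: completeness.}
Take a family as in (b). For $b'$ near $b$ choose isomorphisms
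$\tau_j:F\to F_{b'}$ near $\pi^{-1}(P_j)$, $j=1,2$, which are the identity at
$b$. Given a small $\eta\in C^0$, use $\tau_je^{\eta_j}$ over $P_j$, and apply
the normalization to the pair $(\tau_1e^{\eta_0},\tau_2e^{\eta_0})$ over $P_0$.
This presents the member at $b'$ by a solution $(\theta,\kappa)$ of the cocycle
condition.

Every presentation close to the given one comes from a unique $\eta$. Indeed,
it determines $\eta_1$ and $\eta_2$ directly. They have small norm, because the
distinguished boundary of each of $P_1,P_2$ lies in the interior of the other.
Then $\eta_0$ is determined by the factorization
$\tau_2^{-1}t_2=e^{\eta_0}e^{-X_2}$ with respect to the variable $z_2$.

The cochain $\theta$ is holomorphic in $\eta$ and continuous in $b'$, and its
derivative at $(b,0)$ is $d$. By the implicit function theorem, the solutions
of $\theta(b',\eta)\in H^1(S,V)\oplus C'$ are parametrized by $b'$ and by
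$\ker d=H^0(S,V)$. This proves (b).
\end{proof}

\ssec{} \label{equivariant product}
We will need an equivariant version. Suppose that $F$ is framed, that $D$ is
supported at the origin, and that $(F,D)$ is fixed by a subtorus of
$T\times\BG_m^2$, where $T\subset G$ is a maximal torus. Take $\pi=\on{id}$. The
trivialization of $F$ and the splitting of $C^1$ can be chosen invariant under
the compact form of the subtorus, and then the homeomorphism is equivariant
under this compact group. The part of the subtorus that lies in $T$ acts on
$C^\bullet$ with finitely many weights. So the homeomorphism also commutes
locally with the action of that complex torus, and it preserves the attracting
sets of its one-parameter subgroups.

\bigskip
\centerline{{\bf Part II}: {\Large Universal complexes}}

\section{The gluing theorem}

\ssec{}
For a family $B$, let $\CD(B)$ be the $\infty$-category of locally bounded
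complexes of sheaves on $B$ whose cohomology sheaves are local systems of finite
rank on each $B_\tau$. These categories satisfy descent for open covers. The
pull-back $\CD(B)\to\CD(B\times[0,1])$ is an equivalence, by
\cite[Prop.~2.7.8]{KS}. A {\it universal complex} is an object of
$$\CD(\Sigma)=\lim_{B\in\sF_\Sigma}\CD(B),$$
where the limit is taken with respect to $*$-pull-backs. Its value on an
equivariant family is an equivariant complex. We keep the notation
$\sigma,\Sigma'$ of \ref{Ch}, and we let $K'_\sigma\subset K_\sigma$ be the
complement of the orbit of the origin.

\begin{thm} \label{gluing}
Restriction gives an equivalence
$$\CD(\Sigma)\simeq\CD(\Sigma')\underset{\CD_{\Gamma_\sigma}(K'_\sigma)}\times
\CD_{\Gamma_\sigma}(K_\sigma).$$
\end{thm}

\begin{proof}
The functor $B\mapsto B-B_\sigma$ is right adjoint to the inclusion of
$\sF_{\Sigma'}$ in $\sF_\Sigma$. So $\CD(\Sigma')$ is the limit of
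$\CD(B-B_\sigma)$ over $B\in\sF_\Sigma$. Fix a simplex of $\CD(\Sigma')$ (an
object, a morphism, etc.), and let $\CE(B)$ be the space of its extensions from
$B-B_\sigma$ to $B$. We have to show that
\begin{equation} \label{to show}
\lim_B\CE(B)\to\on{Tot}\CE(\Gamma_\sigma^\bullet\times K_\sigma)
\end{equation}
is an equivalence.

The presheaf $\CE$ is a sheaf, and it does not change when $B$ is replaced by a
neighborhood of $B_\sigma$. We may therefore view it as a presheaf on the
category of germs along $B_\sigma$. This category is a localization of
$\sF_\Sigma$, so the limit is unchanged. On it, $\Ch$ is the quotient sheaf of
the representable presheaf $K_\sigma$ by the free action of $\Gamma_\sigma$.
Thus \eqref{to show} is the map $\Map(pt,\CE)\to\Map(\Ch,\CE)$.

We conclude by the standard argument with the singular construction, cf.\
\cite[Sect.~2.3]{MV}. Put $\Ch_j(B)=\Ch(B\times\Delta^j)$. A contraction of
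$\Delta^j$ shows that $\Ch\to\Ch_j$ is a homotopy equivalence with respect to
the interval $[0,1]$. Since $\CE(B\times[0,1])\simeq\CE(B)$, it follows that
$\Map(\Ch_j,\CE)\simeq\Map(\Ch,\CE)$ for all $j$. Hence
$\Map(\Ch,\CE)\simeq\Map(|\Ch_\bullet|,\CE)$. Finally,
$|\Ch_\bullet|\simeq pt$ by Corollary~\ref{contractible}.
\end{proof}

\ssec{}
Let $\CF$ be a universal complex, and let $i$ be the inclusion of the orbit of
the origin in $K_\sigma$. We call $\CF$ {\it even} if $i^*\CF_{K_\sigma}$ and
$i^!\CF_{K_\sigma}$ have no odd cohomology sheaves, for all $\sigma\in\Sigma$.
We denote their equivariant cohomology, with respect to the identity component
of $\Gamma_\sigma$, by $\CF_\sigma$ and $\CF^!_\sigma$. We call these the
{\it stalk} and the {\it costalk} of $\CF$ at $\sigma$.

For even $\CF$ they are free modules over $\bigotimes_sH^*_{G\times GL_2}(pt)$.
The natural map $\CF^!_\sigma\to\CF_\sigma$ is injective by the localization
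theorem, since the origin is the only point of $K_\sigma$ fixed by the maximal
torus. From now on, a morphism may have any cohomological degree.

\begin{cor} \label{detection}
Let $\CF$ and $\CG$ be even universal complexes on $\Sigma$.

{\em (a)} Every morphism $\CF\to\CG$ on $\Sigma'$ extends to $\Sigma$. The stalk
at $\sigma$ of an extension can be changed by adding any
$\on{Aut}(\sigma)$-invariant module map $\CF_\sigma\to\CG^!_\sigma$ of the same
degree.

{\em (b)} A morphism $\CF\to\CG$ is determined by the maps that it induces on
the stalks $\CF_\tau$, $\tau\in\Sigma$.
\end{cor}

\begin{proof}
By Theorem~\ref{gluing} there is a long exact sequence
$$\dots\to\on{Hom}^j_{\Gamma_\sigma}(i^*\CF_{K_\sigma},i^!\CG_{K_\sigma})\to
\on{Hom}^j_\Sigma(\CF,\CG)\to\on{Hom}^j_{\Sigma'}(\CF,\CG)\to\dots$$
The identity component of the stabilizer has no odd equivariant cohomology. So,
for this group, the two complexes in the first term are sums of evenly shifted
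constant sheaves. The first term is therefore the space of
$\on{Aut}(\sigma)$-invariant module maps $\CF_\sigma\to\CG^!_\sigma$ of degree
$j$, and it vanishes for odd $j$. By induction on $\Sigma$, all odd terms of
the sequence vanish. This gives (a). Part (b) follows by the same induction,
since $\CG^!_\sigma\to\CG_\sigma$ is injective.
\end{proof}

\section{The IC complex and local operators}

\begin{prop} \label{IC}
On unmarked families there is a universal complex $\CI$ whose value on every
prototype is $\IC(K_\sigma)[-\dim K_\sigma]$. It is unique up to a unique
isomorphism, once it is identified with $\BC$ on the families with $D=0$. On a
disjoint union of two families over one base, $\CI$ is the tensor product of
the two complexes $\CI$. On the spaces $Y$ of Proposition~\ref{product}, we have
$\CI=\IC(Y)[-\dim Y]$.
\end{prop}

\begin{proof}
Suppose that $\CI$ has been constructed on $\Sigma'$. By the framed case of
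Proposition~\ref{product}, every point of $K'_\sigma$ has a chart which is
locally a projection with a manifold as fiber. So $\CI_{K'_\sigma}$ is locally
the shifted IC sheaf. It is constant on the dense open set $D=0$, hence it is
canonically $\IC(K'_\sigma)[-\dim K_\sigma]$. We extend it by
$\IC(K_\sigma)[-\dim K_\sigma]$ and apply Theorem~\ref{gluing}.

The intermediate extension is unique up to a contractible choice, which gives
uniqueness. Applied to families with two colors, uniqueness gives the tensor
product formula. The last assertion follows from
Proposition~\ref{product}(a).
\end{proof}

On $\U^k(S)$ the degree of $D$ is bounded, so only finitely many types occur.
Thus we have defined $\CI$ on $\U^k(S)$, and the assertions made in \ref{setup}
are proved. As usual, $R\Gamma$ of a stack is the limit of $R\Gamma$ over the
spaces mapping to it.

\ssec{} \label{twists}
Now consider marked families, and let $\bp=(p_j)_{j\in J}$ be non-negative
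integers. The locus $B^\bp\subset B$ where $D\ge\sum p_jx_j$ is closed, and
$(F,D-\sum p_jx_j)$ is a family over it. Both statements can be checked on
prototypes, where they follow from Lemma~\ref{moduli}. Let $\CI^\bp$ be the
complex $\CI$ of this new family, extended by zero to $B$. It is a universal
complex, and it is even by \ref{plane}.

Let $\BT=T\times\BG_m^2$ and $A=H^*_\BT(pt)=\BC[\fh][\eps_1,\eps_2]$, where the
$\eps_i$ are the tangent weights of $\BA^2$. Let $M_n\subset M_n^*$ be the
$\BT$-equivariant costalk and stalk of $\IC(\U^n)$ at the vertex. By
contraction,
$$M_n=\IH^*_{\BT,c}(\U^n),\qquad M_n^*=\IH^*_\BT(\U^n).$$
Put $M=\bigoplus M_n$ and $M^*=\bigoplus M_n^*$. An $A$-linear operator on
$M^*$ is called {\it symmetric} if it commutes with the Weyl group of
$G\times GL_2$, that is, if it comes from an operator on the
$G\times GL_2$-equivariant stalks.

For families with one mark $x$, a type is a pair $(n;\lambda)$. Here $n$ is the
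multiplicity at $x$, and the partition $\lambda$ lists the other
multiplicities. After restriction to the maximal torus, the stalk of $\CI^p$
at this type is $M^*_{n-p}\otimes\bigotimes M^*_{\lambda_i}$.

\begin{defn}
Let $X$ be a homogeneous symmetric operator sending each $M_n^*$ to $M^*_{n-m}$.
We call $X$ local if, for all $p,q\ge0$ with $q-p=m$ and for every $\Sigma$,
there is a morphism $\CI^p\to\CI^q$ whose stalk at every type is $X\otimes1$.
\end{defn}

Such a morphism is unique, by Corollary~\ref{detection}(b). In particular, the
morphism for $(p+1,q+1)$ is obtained by applying the one for $(p,q)$ to the
family $(F,D-x)$.

\begin{lem} \label{criterion}
Let $X$ be as above, and suppose that the following holds for all $n$, $p$, $q$
with $q-p=m$. If $\phi:\CI^p\to\CI^q$ is a morphism of the same degree as $X$,
defined on the types $\le(n;\emptyset)$, with stalk $X\otimes1$ at all smaller
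types, then
$$\psi=\phi_{(n;\emptyset)}-X$$
sends $M^*_{n-p}$ into $M_{n-q}$. Then $X$ is local.
\end{lem}

\begin{proof}
Suppose that $\phi$ has been constructed on $\Sigma'$. If
$\sigma=(n;\emptyset)$, we extend $\phi$ in any way and then correct its stalk
by $-\psi$, using Corollary~\ref{detection}(a).

Let $\sigma=(n;\lambda)$ with $\lambda\ne\emptyset$. Consider families with two
colors, with $x$ of the first color, whose underlying types lie in $\Sigma'$.
On them we have two morphisms. One is $\phi$. The other is $\phi\otimes1$, where
$\phi$ is applied to the part of the first color only. They have the same
stalks, so they are equal by Corollary~\ref{detection}(b).

Give the marked plane of $K_\sigma$ the first color, and the other planes the
second. We see that $\phi=\phi\otimes1$ on $K'_\sigma$, equivariantly. The
right-hand side is defined on all of $K_\sigma$, because
$(n;\emptyset)\in\Sigma'$, and its stalk at $\sigma$ is $X\otimes1$.
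Theorem~\ref{gluing} gives the required extension.
\end{proof}

\bigskip
\centerline{{\bf Part III}: {\Large The $\CW$-algebra action}}

\section{Recollections on the affine plane} \label{recollection}

\ssec{}
We use the results (A)--(C) below, from \cite[Chapters 4, 6, 8 and
Appendix~B]{BFN}. The signs fixed there by a choice of polarization are
absorbed into the identifications.

Fix a Borel subgroup containing $T$. Let $\Phi_T$ be the hyperbolic restriction
$i^*j^!$ from $\U^n$ to $(\U^n)^T=\Sym^n\BA^2$, where $j$ is the inclusion of
the attracting set. For a simple root $\alpha$, let $G_\alpha$ be the
corresponding Levi subgroup and $Z_\alpha$ its connected center. Let
$\Phi_\alpha$ be the hyperbolic restriction to
$(\U^n)^{Z_\alpha}=\U^n_{SL_2}$. Each of these functors maps naturally to the
$*$-restriction.

Given a vector space $E$ and a surface $S'$, place a copy of $E\otimes\BC_{S'}[2]$
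on the small diagonal of $\Sym^dS'$ for every $d\ge1$. Take the symmetric
algebra of their sum with respect to addition of cycles, and let $\Fock^j(E)$
be its component on $\Sym^jS'$.

\medskip
\noindent{\bf (A)} {\it There are isomorphisms of semisimple perverse sheaves
$$\Phi_T\IC(\U^n)\simeq\Fock^n(\fh),\qquad
\Phi_\alpha\IC(\U^n)\simeq\bigoplus_j\on{add}_*\bigl(\IC(\U^{n-j}_{SL_2})
\boxtimes\Fock^j(\alpha^\perp)\bigr).$$
At a general point of each stratum they are given by factorization and the Thom
isomorphism. They are compatible with the transitivity of hyperbolic
restriction, via $\fh=\BC\alpha\oplus\alpha^\perp$.}

\ssec{}
The equivariant stalk of $\bigoplus_n\Fock^n(\fh)$ at the origin is a polynomial
ring $N^*=A[u]$. Its variables $u_d(\mu)$, for $d\ge1$, are linear in
$\mu\in\fh$ and have cohomological degree $-2$. The costalk is the subring
$N=A[\eps_1\eps_2u]$. There are inclusions
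\begin{equation} \label{lattices}
M\subset N\subset N^*\subset M^*_{SL_2}\otimes N^*_\perp\subset M^*,
\end{equation}
which are generically isomorphisms. Here $N^*_\perp$ is generated by the
$u_d(\mu)$ with $\mu\perp\alpha$, and the fourth term is the stalk of
$\Phi_\alpha\IC$.

For $d>0$, let $P_{-d}(\mu)$ be the multiplication by $\eps_1\eps_2u_d(\mu)$,
and let $P_d(\mu)$ be the derivation with
$P_d(\mu)u_e(\nu)=-d\,\delta_{d,e}(\mu,\nu)$. Put $P_0(\mu)=(\mu,\ba-c_1\varrho)$,
where $\varrho$ is half the sum of the positive roots. Then
$$[P_m(\mu),P_n(\nu)]=-m\,\delta_{m,-n}(\mu,\nu)\,c_2.$$
These are the modes of a Heisenberg vertex algebra $\on{Heis}(\fh)$ over
$\BC[c_1,c_2]$. It contains Virasoro subalgebras $\on{Vir}_\alpha$, with modes
$$L^\alpha_m=-\frac14\sum_j{:}P_j(\alpha)P_{m-j}(\alpha){:}
-\frac{m+1}2\,c_1P_m(\alpha).$$
Define
$$\CW=\bigcap_{\alpha\ \mathrm{simple}}\on{Vir}_\alpha\otimes\on{Heis}(\alpha^\perp)
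\subset\on{Heis}(\fh).$$
In \cite{BFN} this is done over $\BC[\eps_1,\eps_2]$, which is free over
$\BC[c_1,c_2]$; the difference is immaterial.

\medskip
\noindent{\bf (B)} {\it The algebra $\CW$ is an integral form of the principal
$\CW$-algebra of $\fg$. It is freely generated by $r$ fields, which modulo
$(c_1,c_2)$ are basic invariant polynomials in the fields $P(\mu)$.}

\medskip
\noindent{\bf (C)} {\it The modes $v_m$ of the elements $v\in\CW$ preserve $M$ and
$M^*$, and commute with the Weyl group of $G$. The module $M$ is the universal
Verma module: the ordered monomials in the negative modes of the generators,
applied to $1\in M_0$, form an $A$-basis.}

\ssec{} \label{remarks on W}
By (B), $\CW$ is a direct summand of $\on{Heis}(\fh)$ as a $\BC[c_1,c_2]$-module.
So the products $v_{(j)}w$ with $j\ge0$ are divisible by $c_2$ in $\CW$. The
Virasoro field $L\in\CW$ has modes
$$L_m=-\frac12\sum_{i,j}{:}P_j(\mu_i)P_{m-j}(\mu_i){:}-(m+1)\,c_1P_m(\varrho),$$
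where the $\mu_i$ are an orthonormal basis of $\fh$. The field $L/c_2$ has
central charge $r+12(\varrho,\varrho)c_1^2/c_2$, and
$12(\varrho,\varrho)=h^\vee\dim\fg$. Also
$\chi_L=-\frac12(\ba,\ba)+\frac12(\varrho,\varrho)c_1^2$.

The isomorphisms in (A) are equivariant under the connected group $GL_2$. So
the involution exchanging $\eps_1$ and $\eps_2$ fixes the $u_d(\mu)$, and
commutes with all the $v_m$. Together with (C), this shows that the $v_m$ are
symmetric.

\section{Locality of the $\CW$-algebra}

\begin{thm} \label{locality}
For every homogeneous $v\in\CW$ and every $m\in\BZ$, the operator $v_m$ is local.
\end{thm}

We will verify the hypothesis of Lemma~\ref{criterion} for $X=v_m$. Let $\phi$
and $\psi$ be as in that lemma. Put $s=n-p$ and $t=n-q$; we may assume that
$s,t\ge0$. We have to prove that
\begin{equation} \label{divisibility}
\psi(M_s^*)\subset M_t.
\end{equation}

\begin{lem} \label{abelian}
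We have $\psi(N_s^*)\subset N_t$.
\end{lem}

\begin{proof}
We evaluate $\phi$ on a family with several torus-fixed points. Let $Y_l$ be the
space of pairs $(F,D)$ of charge $l$ on $\BP^1\times\BP^1$ that are framed along
$\BP^1\times\infty$ and trivial on a general line $z_1=\mathrm{const}$. For each
such line, the pairs that are trivial and nonsingular on it form a copy of
$\U^l$. By \ref{transition} and Lemma~\ref{moduli}, these copies glue to a
$\BT$-equivariant family on the surface $S'=\BP^1\times\BA^1$. Mark the point
$x=(0,0)$. On $Y_n$, the complexes $\CI^p$ and $\CI^q$ are the shifted IC sheaves
of the closed subspaces $Y_s$ and $Y_t$.

The complex $\Phi_T\IC(Y_l)$ on $\Sym^lS'$ is $\Fock^l(\fh)$. Indeed, this is true
locally by (A). By factorization, the local systems on the strata are
determined by those on the small diagonals, which are constant because $S'$ is
simply connected. The equivariant cohomology of $\bigoplus_l\Phi_T\IC(Y_l)$ is
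thus the symmetric algebra on copies of $\fh\otimes H^*_\BT(S')$.

The $\BT$-fixed points of $\Sym^lS'$ are the cycles
$(l-j)\cdot(0,0)+j\cdot(\infty,0)$. Near such a point $Y_l$ is
$\U^{l-j}\times\U^j$, so the sum of all the stalks is a polynomial ring
$A[u^0,u^\infty]$ in two sets of variables. The $A$-module $H^*_\BT(S')$ has the
basis $1$, $[0\times\BA^1]$. Hence restriction to the fixed points has the image
$$\Lambda=A[u^0+u^\infty,\ \eps_1u^0]\subset A[u^0,u^\infty].$$

The map induced by $\Phi_T(\phi)$ preserves $\Lambda$, since it is defined on
global cohomology. So does $X\otimes1$, since $X$ is built from multiplications
by $\eps_1\eps_2u^0$ and derivatives with respect to $u^0$. For $j>0$, the
corresponding fixed point of $Y_n$ has type $(n-j;(j))<(n;\emptyset)$, so the
two maps agree there.

Take $\xi(u)\in N_s^*$, and apply the difference of the two maps to
$\xi(u^0+u^\infty)\in\Lambda$. The result is $(\psi\xi)(u^0)$, and it lies in
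$\Lambda$. Substituting $u^\infty=-u^0$, we find $\psi\xi\in A[\eps_1u]$. By
symmetry $\psi\xi\in A[\eps_2u]$, and the intersection of these two rings
is $N$.
\end{proof}

By the localization theorem, $M=N$ and $N^*=M^*$ after localization at the
prime $(\eps_1)$ or $(\eps_2)$, since the corresponding subtori contain $T$.

\begin{lem} \label{rank one}
For $\fg=\mathfrak{sl}_2$ and $m\ne0$, the operator $L_m$ is local.
\end{lem}

\begin{proof}
Both $\phi$ and $L_m$ preserve $M$, and $M_0=M_0^*$. So \eqref{divisibility} is
clear if $s=0$ or $t=0$. Let $s,t>0$. We will show that $\psi=0$.

The map $\psi$ has degree $4$. A monomial of length $l$ in the $u_d$ has degree
$-2l$, while $N_t$ lives in degrees $\ge2$. By Lemma~\ref{abelian}, $\psi$ kills
all monomials of length $\ge2$, and $\psi(u_s)=c\,\eps_1\eps_2u_t$ for some
$c\in\BC$. For $d>0$ we have
$$L_{-d}1=-\tfrac12\,\ell_d\,P_{-d}1-\tfrac14\sum_{0<j<d}P_{-j}P_{j-d}1,
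\qquad\ell_d=\alpha(\ba)-d\,c_1.$$
Therefore $\psi(L_{-s}1)=-\frac12c\,\eps_1\eps_2\ell_sP_{-t}1$, and this element
lies in $M_t$. The module $M_t$ is free, and it agrees with $N_t$ at $(\eps_1)$
and $(\eps_2)$. It follows that $c\,\ell_sP_{-t}1\in M_t$.

This element has degree $4$, so by (C) it is a scalar multiple of $L_{-t}1$. If
$t\ge2$, then $L_{-t}1$ contains quadratic terms. If $t=1$, then $s\ne1$ because
$m\ne0$, so $\ell_s$ is not proportional to $\ell_1$. In both cases $c=0$.
\end{proof}

\ssec{} \label{fixed points}
We return to general $\fg$ and $v_m$. Since $M_t$ is free, it is enough to check
\eqref{divisibility} after localization at each prime $\fp\subset A$ of height
one. We have
$$M_t^*/M_t=H^*_\BT(\U^t-\{\text{vertex}\},\IC).$$
This vanishes at $\fp$ unless $\fp$ is the ideal of a subtorus $\BT'$ of
codimension one which fixes a point $(F,D)$ other than the vertex.

If $T\subset\BT'$, then $F$ is trivial, and $\fp$ is $(\eps_1)$ or $(\eps_2)$.
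This case is settled by Lemma~\ref{abelian}.

Otherwise $\BT'$ surjects onto $\BG_m^2$. Then $D$ is supported at the origin,
so $F$ is nontrivial. The bundle $F$ reduces to the centralizer of the identity
component of $T\cap\BT'$, which must therefore be a Levi subgroup of semisimple
rank one. As $\psi$ is symmetric, we may assume that it is $G_\alpha$ for a
simple root $\alpha$. Thus $Z_\alpha\subset\BT'$, and $F$ is an $SL_2$-bundle.
The root $\alpha$ is nontrivial on $\BT'$, for otherwise $\BT'$ would contain the
dilations.

The $\BT'$-fixed locus consists of finitely many $\BT$-orbits. Indeed, an
equivariant bundle of rank two on $\BP^2$ is given by three filtrations of a
plane \cite{Kl}, so there are countably many such bundles. The equivariant
framings of each of them form one $T$-orbit, because $\alpha$ is nontrivial on
$\BT'$. A complex variety that is a countable union of orbits is a finite
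union of orbits.

So the fixed locus in $\U^t-\{\text{vertex}\}$ is a finite disjoint union of
one-dimensional orbits. By the localization theorem, $(M_t^*/M_t)_\fp$ embeds
into the sum of the $\BT'$-equivariant stalks of $\IC$ at one point of each
orbit, taken over the residue field $\BC(\fp)$.

Let $F$ be the bundle at such a point, and put $e=k(F)>0$. For any $l\ge e$, the
stalk of $\IC(\U^l)$ at $(F,(l-e)\cdot0)$ is $M^*_{l-e}$, by
Proposition~\ref{IC}. Here $\BT'$ acts through a homomorphism $\BT'\to\BT$, given
by its action on the fiber of $F$ and on the tangent space at the origin.
Restriction to these stalks, for all $l$, defines a map
$$\res_F:M^*\to M^*\otimes_A\BC(\fp),$$
where the tensor product is taken along this homomorphism. The type
$(n-e;\emptyset)$ is smaller than $(n;\emptyset)$, so
$\res_F\circ\,\phi_{(n;\emptyset)}=X\circ\res_F$. The next lemma then gives
$\res_F\circ\,\psi=0$. This proves \eqref{divisibility} at $\fp$, and with it
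Theorem~\ref{locality}.

\begin{lem}
The map $\res_F$ commutes with all the operators $v_m$.
\end{lem}

\begin{proof}
Let $\fg=\mathfrak{sl}_2$. By Lemma~\ref{rank one}, $L_m$ is induced by a
universal morphism for $m\ne0$, so it commutes with $\res_F$. Then so does
$L_0$, since $[L_1,L_{-1}]=2c_2L_0$ and $c_2\notin\fp$.

In general, the last inclusion in \eqref{lattices} is an isomorphism at $\fp$,
because $Z_\alpha\subset\BT'$. We claim that on $M^*_{SL_2}\otimes N^*_\perp$ we
have
\begin{equation} \label{res}
\res_F=\on{eu}\cdot(\res_F^{SL_2}\otimes1),
\end{equation}
where $\on{eu}$ is the Euler class of the repelling part of
$H=H^1(\BP^2,\ad F(-\ell_\infty))$. This scalar depends only on $F$. The
right-hand side commutes with $\on{Vir}_\alpha$, by the case just treated. It
commutes with $\on{Heis}(\alpha^\perp)$, including the zero modes, since a
character of $G_\alpha$ has the same weight on the fibers of $F$ at the origin
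and at infinity. So \eqref{res} implies the lemma.

To prove \eqref{res}, use \ref{equivariant product} to identify $\U^l$ near
$y=(F,(l-e)\cdot0)$ with $H\times\U^{l-e}$. Let $f$ be the second projection. The
Thom isomorphism gives, near $y$ and up to a shift, an isomorphism
$$\iota:\Phi_\alpha\IC(\U^l)\simeq f^*\Phi_\alpha\IC(\U^{l-e}).$$
Under $\iota$, the natural maps to the $*$-restriction differ by the factor
$\on{eu}$. So it is enough to show that $\iota$ is compatible with the
decompositions (A) of its two sides.

The summands are IC sheaves of strata, so this may be checked at a general
point $y'=(F',\sum\lambda_is_i)$ of each stratum of $\U^l_{SL_2}$ near $y$. At
$y'$ there are two $Z_\alpha$-equivariant product charts to
$\prod\U^{\lambda_i}$. One is the factorization, and the other is $f$ followed
by the factorization. Each identifies the stalk of $\Phi_\alpha\IC$ at $y'$ with
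the tensor product of the stalks of $\Phi_\alpha\IC(\U^{\lambda_i})$ at the
vertices. We have to see that the two identifications agree.

The two charts induce the same identification on the $Z_\alpha$-equivariant
stalk of $\CI$ at $y'$. Indeed, over this point they differ by germs of
coordinate changes and of $G_\alpha$-valued gauge transformations. These can be
deformed to the identity, by scaling and because $G_\alpha\times GL_2$ is
connected. Now the equivariant stalk of $\Phi_\alpha\IC$ is a free module, and by
localization it embeds into the equivariant stalk of $\IC$. In either chart this
embedding is the one for $\prod\U^{\lambda_i}$, multiplied by the Euler class of
the repelling part of $H^1(\BP^2,\ad F'(-\ell_\infty))$. This class is nonzero
and is the same for both charts. Hence the identifications agree.
\end{proof}

\section{Proof of the main theorem}

\ssec{The operators}
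The stack $\U^k(S)\times S^J$ carries a tautological marked family. Subtraction
of $\sum p_jx_j$ identifies its closed substack $\{D\ge\sum p_jx_j\}$ with
$\U^{k-|\bp|}(S)\times S^J$, where $|\bp|=\sum p_j$. Hence
$$H^*(\U^k(S)\times S^J,\CI^\bp)=\BH_{k-|\bp|}\otimes H^*(S^J).$$
Take one mark. By Theorem~\ref{locality}, $v_m$ defines a universal morphism
$\CI^p\to\CI^{p+m}$, and so an $H^*(S)$-linear map
$$\mathbf v_m:\BH_k\otimes H^*(S)\to\BH_{k-m}\otimes H^*(S).$$
It does not depend on the choice of a large $p$. We set
$$v_m(\gamma)\xi=\int_S\gamma\cdot\mathbf v_m(\xi\otimes1).$$

\ssec{Relations at one point}
The Chern classes of the tangent space at the mark define universal morphisms,
whose stalks are the multiplications by $c_1$ and $c_2$. By
Corollary~\ref{detection}(b), any identity between the operators $v_m$ on $M^*$,
with coefficients in $\BC[c_1,c_2]$, holds between the corresponding universal
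morphisms. This gives (1).

It also gives the formula for the modes of ${:}vw{:}$ as a normally ordered sum
of compositions of $\mathbf v_j$ and $\mathbf w_{m-j}$. On a given $\Sigma$ the
sum is finite, since $\CI^q=0$ for large $q$. By Poincar\'e duality on $S$,
$$\int_S\gamma\cdot\mathbf v_j\mathbf w_l(\xi\otimes1)
=\sum v_j(\gamma')w_l(\gamma'')\xi.$$
This proves (2).

On the locus $D=0$ only the type $(0;\emptyset)$ occurs. There the morphism
attached to $v_0$ and the characteristic class $\chi_v$ have the same stalk.
This proves (4).

\ssec{The commutator}
Take two marks $x,y$, and let $p,q$ be large. Applying the morphism of $v_m$ to
the family $(F,D-qy)$ with the mark $x$, we obtain
$v_m[x]:\CI^{(p,q)}\to\CI^{(p+m,q)}$. We define $w_n[y]$ in the same way.

Let $Q=c_2^{-1}[v_m,w_n]$. By the commutator formula in $\CW$,
$$Q=\sum_{j\ge0}\binom{m+|v|-1}{j}\bigl(c_2^{-1}v_{(j)}w\bigr)_{m+n},$$
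so $Q$ is local. The local cohomology of $\CS$ along the section $x$ begins in
degree $4$. So the Thom class of this section is canonical, and its pull-back by
$y$ is a universal morphism $\BC_{\{x=y\}}\to\BC[4]$. Let $\Delta_*Q$ be the
composition
$$\CI^{(p,q)}\to\CI^{(p,q)}\otimes\BC_{\{x=y\}}\overset{Q}\longrightarrow
\CI^{(p+m,q+n)}\otimes\BC_{\{x=y\}}\to\CI^{(p+m,q+n)},$$
where the last arrow is given by the Thom class. We claim that
\begin{equation} \label{commutator}
v_m[x]\,w_n[y]-w_n[y]\,v_m[x]=\Delta_*Q.
\end{equation}

By Corollary~\ref{detection}(b), it is enough to compare stalks. At a type with
$x\ne y$, the two operators act on different tensor factors, and both sides
vanish. At a type with $x=y$, the left-hand side is $[v_m,w_n]\otimes1$. The
Thom class restricts to the Euler class $c_2$, so the right-hand side is
$c_2Q\otimes1$. This proves \eqref{commutator}.

Evaluate \eqref{commutator} on $\U^k(S)\times S\times S$, multiply by
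$\beta\otimes\gamma$, and integrate over $S\times S$. The left-hand side gives
the supercommutator $[v_m(\beta),w_n(\gamma)]$. By the projection formula, the
right-hand side gives $Q(\beta\gamma)$. This is (3), and Theorem~\ref{main} is
proved. Formula \eqref{Vir} follows from \ref{remarks on W}. \qed

\ssec{Proof of Corollary \ref{Verma}}
Stability can be tested on a smooth curve of high degree that misses $D$, see
\cite{Bal}. So it is an open condition in families. A stable bundle has
$H^0(S,\ad F)=0$. Since $-K_S$ has a nonzero section, Serre duality gives
$H^2(S,\ad F)=0$. Thus $\BH_k=\IH^*(\U^k(S))$. By Riemann--Roch,
$$\dim\U^k(S)=2h^\vee k-\dim\fg\cdot\chi(\CO_S),$$
so this space is empty unless $k>0$.

With the IC normalization of degrees, $L_m$ has degree $4$, and integration over
$S$ has degree $-4$. So the operators $L_m(1)$ preserve each of the spaces in
the corollary. By \eqref{Vir}, they form a Virasoro algebra of central charge
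$c=r\,c_2(S)+h^\vee\dim\fg\cdot K_S^2>1$.

The operator $L_0(1)$ is induced by an endomorphism of degree zero of the IC
sheaf. It is therefore determined by its restriction to the dense open locus
$D=0$. By Theorem~\ref{main}(4) it is the scalar
$$k+\frac{h^\vee\dim\fg}{24}\,K_S^2>0.$$
For $c>1$, every Verma module of positive lowest weight is irreducible
\cite[Lecture~8]{KR}, and so it is also a dual Verma module. In a module on
which $L_0$ is semisimple, any extension of a Verma module by a dual Verma
module splits. Every finitely generated submodule of our module has a finite
filtration whose quotients are lowest weight modules of positive weight. It is
therefore a direct sum of irreducible Verma modules, and so is the whole
module. Finally, $L_{-1}(1)$ is injective on a Verma module. \qed

\end{document}
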